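\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\le{\leqslant}
\def\ge{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Suppression of shocks in periodic media]{Suppression of shocks in hyperbolic equations\\ with periodic coefficients}
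\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the one-dimensional quasilinear wave equation in an $\eps$-periodic medium, with a nonlinearity of degree $p\ge2$. Homogenization replaces it by a system with constant coefficients, in which a wave of small amplitude $a$ breaks at a time of order $a^{1-p}$. We prove that the true wave behaves differently in every periodic medium whose impedance is nonconstant and of bounded variation; layered media are included. If $p\ge5$ and $a^{p-1}\le c\eps^2$, no shock ever forms: the solution stays regular for all times, decays, and scatters. If $p=2,3,4$, the life span exceeds the homogenized one by a power of $\eps^2/a^{p-1}$. The impedance cannot be taken constant, and the threshold $a^{p-1}\sim\eps^2$ is sharp for our estimates. The proof rests on a dispersive estimate for the linear operator which covers all spectral bands at once.
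\end{abstract}

\maketitle

\section*{Introduction}

Homogenization describes waves in a periodic medium up to a certain time. This paper is about what happens after that time, when the equation is nonlinear. The homogenized equation predicts a shock. We show that the periodic structure delays this shock, and that for nonlinearities of degree at least five it removes the shock altogether.

\subsection{The class of equations}\label{s01}
Let $\eps\in(0,1]$. For the stress $\sigma(x,\tau)$ and the velocity $v(x,\tau)$, where $x,\tau\in\R$, consider the system
\begin{equation}\label{sys}
\partial_\tau\, e(x/\eps,\sigma)=\partial_x v+f_1,\qquad
\rho(x/\eps)\,\partial_\tau v=\partial_x\sigma+f_2 .
\end{equation}
The strain is given by $e(y,\sigma)=\kappa(y)\sigma+N(y,\sigma)$. The functions $\rho$, $\kappa$, $N$ are real, measurable and $1$-periodic in $y$, and
\begin{equation}\label{ell}
0<c_0\le\rho(y),\ \kappa(y)\le c_1<\infty .
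\end{equation}
The function $N$ is smooth in $\sigma$ for $|\sigma|\le\sigma_*$. For an integer $p\ge2$, called the \emph{degree}, we assume that
\begin{equation}\label{N}
|\partial_\sigma^lN(y,\sigma)|\le C_l|\sigma|^{\max\{p-l,0\}},\quad l=0,1,\dots;
\qquad |\partial_\sigma N|\le c_0/2 .
\end{equation}
The last inequality is achieved by decreasing $\sigma_*$. The system \eqref{sys} describes elastic rods, gas flow in Lagrangian coordinates, and plane electromagnetic waves. Our only structural assumption is the following.

\begin{condition}\label{imp}
The impedance $Z=\sqrt{\rho/\kappa}$ has bounded variation on a period and is not almost everywhere constant.
\end{condition}

We put $\bu=(\sigma,v)$ and $\bff=(f_1,f_2)$. The medium is at rest for $\tau\le0$ and is excited by a source of amplitude $a$:
\begin{equation}\label{src}
\bff=0\ \text{ for }\tau\notin[0,1],\qquad
\sup_{\tau\in\R}\sum_{j\le s}\bigl(\|\partial_\tau^j\bff\|_{L_1}+\|\partial_\tau^j\bff\|_{L_2}\bigr)\le a .
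\end{equation}
No smoothness in $x$ is required. The Cauchy problem reduces to this one; see Subsection~\ref{cauchy}. By a \emph{solution} on $(-\infty,T)$ we mean a real function $\bu\in C^1((-\infty,T);H^1(\R))$ that vanishes for $\tau\le0$ and satisfies \eqref{sys} and $|\sigma|\le\sigma_*$. Wherever $\bff=0$, such a solution is locally Lipschitz in $(x,\tau)$, so it contains no shock.

The \emph{homogenized system} is
\begin{equation}\label{hom}
\partial_\tau\,\overline e(\sigma)=\partial_xv+f_1,\qquad \overline\rho\,\partial_\tau v=\partial_x\sigma+f_2,
\end{equation}
where the bar denotes the mean in $y$.

\subsection{Linear equations}
If $N=0$, then \eqref{sys} reduces to a wave equation with the operator $\mathcal A_\eps=f^\eps Dg^\eps Df^\eps$, where $D=-i\partial_x$, $f=\kappa^{-1/2}$, $g=\rho^{-1}$, and $f^\eps(x)=f(x/\eps)$. For operators of this type, in any dimension, Birman and Suslina \cite{BSu} approximated the cosine $\cos(\tau\mathcal A_\eps^{1/2})$, bordered by $f^\eps$ and $(f^\eps)^{-1}$, by its homogenized counterpart. The error in the $(H^2\to L_2)$-norm is $O((1+|\tau|)\eps)$. Dorodnyi and Suslina \cite{DSu1}, whose paper is our starting point, showed that the quality of this approximation is governed by the expansion of the lowest band functions at zero. They proved that $H^2$ is optimal when the cubic coefficient is nonzero. When it vanishes, as it does here, they replaced $H^2$ by $H^{3/2}$. In \cite{DSu2} they improved the error in the latter case to $O((1+|\tau|)^{1/2}\eps)$, and showed that this is sharp if the quartic coefficient is nonzero.

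Thus the homogenized equation is reliable for $\tau\ll\eps^{-2}$. On the scale $\tau\sim\eps^{-2}$ dispersion appears \cite{SaSy,La}, and effective equations of higher order reach any fixed power of $\eps^{-1}$ \cite{ALR}. Waves near the edges of the higher bands are treated in \cite{Do}.

\subsection{Quasilinear equations}
In one dimension a homogeneous medium does not disperse waves, and arbitrarily small smooth data develop singularities. This was proved by Lax \cite{Lax} for $p=2$; for degenerate nonlinearities see Klainerman and Majda \cite{KlMa}. The time of breaking is of order $a^{1-p}$. With variable coefficients, singularities still form if the initial gradient is large compared with the variation of the medium \cite{CYZ}.

LeVeque and Yong \cite{LeY} discovered numerically that in a layered medium with varying impedance small waves do not appear to break. Ketcheson and LeVeque \cite{KeLe} studied this effect further and proposed an empirical criterion for it. The rigorous results known to us are of two kinds. Long wave approximations have been justified for model equations on the time scale $\eps^{-2}$; see, e.g., \cite{ChS}. Temple and Young \cite{TY} constructed special time-periodic solutions without shocks for the Euler equations with nonconstant entropy. To our knowledge, for no system \eqref{sys} whose homogenized waves break was it known that all small localized waves stay regular.

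\subsection{Main results of the paper}
Put
$$
\mu=a^{p-1}\eps^{-2}.
$$
The homogenized breaking time is of order $\eps^{-2}\mu^{-1}$. So $\mu$ is small exactly when the predicted shock lies beyond the time $\eps^{-2}$ at which linear homogenization ends. Under Condition~\ref{imp} we prove the following for $\mu\le c$, with constants independent of $\eps$.

If $p\ge5$, \emph{the solution exists for all times}, and
$$
\|\bu(\tau)\|_{L_\infty}+\|\partial_\tau\bu(\tau)\|_{L_\infty}+\|\partial_x\bu(\tau)\|_{L_\infty}
\le Ca(1+\eps^2\tau)^{-1/3},\qquad\tau\ge1 .
$$
It approaches a solution of the linear periodic system as $\tau\to\infty$ (Theorem~\ref{global}).

If $p=2,3,4$, the solution exists up to the time $\eps^{-2}(c/\mu)^{\nu}$, for any $\nu<3/(4-p)$ (Theorem~\ref{long}). That is, $\nu<3/2$ for $p=2$, $\nu<3$ for $p=3$, and $\nu$ is arbitrary for $p=4$, whereas homogenization gives $\nu=1$. The case $p=2$ covers the medium of \cite{LeY} and the Euler equations with periodic entropy.

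Both hypotheses are needed. There are periodic media of constant impedance in which waves break at the time $a^{1-p}$ (Proposition~\ref{const}). The uniform estimates fail as $\mu\to\infty$ (Theorem~\ref{sharp}).

We do not prove global regularity for $p\le4$. In particular, the quadratic case observed in \cite{LeY} is settled only in the form of a delay. Nor do we claim that a shock does form when $\mu$ is large. The method is one-dimensional.

\subsection{Method}
A nonlinearity transfers energy to all spectral bands. Hence approximations near the bottom of the spectrum are not enough for a result that is global in time. We prove a decay estimate for the full linear group, with a fixed loss of derivatives and no assumption on the gaps (Theorem~\ref{disp}). The coefficients may be discontinuous, and the gaps may be arbitrarily narrow.

The starting point is the integral representation of the quasimomentum due to Marchenko and Ostrovskii \cite{MO}, which shows that its third derivative is positive on the bands. The quasimomentum has been used to study the decay of waves for Hill operators by Korotyaev \cite{Ko} and Cuccagna \cite{Cu}, and for discrete Schr\"odinger operators by Damanik, Fillman, and Young \cite{DFY}. We add two bounds that are uniform near narrow gaps. One is a differential inequality for the group velocity. The other is a bound on the variation of the Bloch projections, obtained by counting zeros of entire functions.

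The nonlinear argument combines energy estimates with decay, following Klainerman and Ponce \cite{KlP} and Shatah \cite{Sh}. The use of Airy-type $(L_1\to L_q)$-bounds is taken from the work of Mielke and Patz \cite{MiP} on atomic chains. The coefficients cannot be differentiated, so all regularity is measured by time derivatives. Lemma~\ref{repr} pays for the loss in the decay estimate with such derivatives.

\subsection{Plan of the paper}
Chapter~1 (Sections 1, 2) derives the existence of solutions from an assumed decay estimate; periodicity plays no role there. Chapter~2 (Sections 3, 4) studies the periodic operator with period one. In Chapter~3 (Sections 5--7) we pass to period $\eps$, obtain the main results, discuss their sharpness, and give applications.

\subsection{Notation}
We write $\|\cdot\|_q$ for the norm in $L_q(\R)$, $\partial=\partial_\tau$, and $\jp z=(1+z^2)^{1/2}$. For $q\in(4,\infty]$ we put
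$$
\theta(q)=\tfrac13\bigl(1-\tfrac1q\bigr).
$$
We use the matrices
$$
Q=\diag\{\kappa,\rho\},\qquad \Pi=\diag\{1,0\},\qquad b=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
$$
The constants $C,c>0$ may depend on the medium and on fixed exponents, but never on $\eps$, $a$, $\tau$, or $T$.

\section*{Chapter 1. Abstract scheme}

In this chapter $\kappa(x)$, $\rho(x)$, $N(x,\sigma)$ are arbitrary functions subject to \eqref{ell} and \eqref{N}. The number $\eps\in(0,1]$ enters only through Condition~\ref{dec}. All constants depend only on $p$, $\sigma_*$, the constants in \eqref{ell}, \eqref{N}, \eqref{deceq}, and the parameter $\delta$ below.

\section{The linear equation}

\subsection{The operator $\cL$}
The operator $\cL=iQ^{-1}b\,\partial_x$, with domain $H^1(\R;\mathbb C^2)$, is selfadjoint in $L_2(\R;\mathbb C^2)$ with the weight $Q$. The linear system $Q\partial\bu=b\partial_x\bu$ is $\partial\bu+i\cL\bu=0$. Put $R=(I-i\cL)^{-1}$. Since $\|\partial_x\bu\|_2\le C\|\cL\bu\|_2$, both $R$ and $R^*$ map $L_2$ boundedly to $H^1$. By embedding and duality,
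\begin{equation}\label{R}
\|R\|_{L_2\to L_q}\le C\quad(2\le q\le\infty),\qquad \|R\|_{L_1\to L_2}\le C .
\end{equation}

We consider functions $h\in C^1(\R)$ with
\begin{equation}\label{h}
|h(z)|+\jp z|h'(z)|\le\jp z^{-5}.
\end{equation}
The operators $R^5$ and $(I+\cL^2)^{-5}$ are constant multiples of $h(\cL)$ for such $h$.

\begin{condition}\label{dec}
For each $q\in(4,\infty]$ and each $h$ satisfying \eqref{h},
\begin{equation}\label{deceq}
\|e^{-i\tau\cL}h(\cL)\|_{L_1\to L_q}\le C(q)\jp{\eps^2\tau}^{-\theta(q)},\qquad\tau\in\R .
\end{equation}
\end{condition}

\subsection{Estimates averaged in time}
Let $T=\eps^{-2}\Theta$ with $\Theta\ge1$. We put
$$
[\bw]_{\alpha,q}=\Bigl(\frac1T\int_0^T\|\bw(\tau)\|_q^\alpha\,d\tau\Bigr)^{1/\alpha}.
$$
This quantity is nondecreasing in $\alpha$.

\begin{proposition}\label{avg}
Assume Condition~\emph{\ref{dec}}. For $0<\delta<1/4$ and $1\le\beta\le2$,
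\begin{align*}
[e^{-i\tau\cL}R^5\bg]_{4,4}&\le C\Theta^{\frac1{12}-\frac1{3\beta}+\delta}\|\bg\|_\beta,\\
[e^{-i\tau\cL}R^5\bg]_{3,\infty}&\le C\Theta^{-\frac1{3\beta}+\delta}\|\bg\|_\beta .
\end{align*}
\end{proposition}

\begin{proof}
Let $\beta=1$. By \eqref{R}, the operators $e^{-i\tau\cL}R^5$ are uniformly bounded from $L_1$ to $L_2$. Interpolation with \eqref{deceq}, for $q$ close to $4$, bounds their $(L_1\to L_4)$-norm by $C\jp{\eps^2\tau}^{-1/4+\delta}$. Integrating this bound, and \eqref{deceq} with $q=\infty$, we obtain both inequalities.

Let $\beta=2$ and $\mathcal T\bg=e^{-i\tau\cL}R^5\bg$. The operator $\mathcal T\mathcal T^*$ is the convolution in time with $e^{-i\tau\cL}(I+\cL^2)^{-5}$. By \eqref{deceq} with $q=\infty$ and the Riesz--Thorin theorem, the $(L_{q'}\to L_q)$-norm of this kernel is at most $C\jp{\eps^2\tau}^{-\gamma}$, where $\gamma=\frac13(1-\frac2q)$. If $\alpha\ge2$ and $\alpha\gamma<2$, Young's inequality gives
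$$
\|\mathcal T\|^2_{L_2\to L_\alpha((0,T);L_q)}\le C\|\jp{\eps^2\tau}^{-\gamma}\|_{L_{\alpha/2}(-T,T)}\le CT^{2/\alpha}\Theta^{-\gamma}.
$$
Hence $[\mathcal T\bg]_{\alpha,q}\le C\Theta^{-\gamma/2}\|\bg\|_2$. Take $(\alpha,q)=(4,4)$ and $(3,\infty)$. The remaining values of $\beta$ follow by interpolation.
\end{proof}

\subsection{A representation of solutions}
Let $\mathfrak S_T$ be the class of real functions in $C^\infty((-\infty,T];H^1)$ that vanish for $\tau\le0$. Put $\mathcal D=1+\partial$.

\begin{lemma}\label{repr}
Let $\bw\in\mathfrak S_T$ and $\bF=\partial\bw+i\cL\bw$. Then
\begin{equation}\label{repreq}
\bw(\tau)=\int_0^\tau e^{-i(\tau-\tau')\cL}R^5\mathcal D^5\bF(\tau')\,d\tau'-\sum_{l=0}^4R^{l+1}\mathcal D^l\bF(\tau).
\end{equation}
\end{lemma}

\begin{proof}
We have $(I-i\cL)\bw=\mathcal D\bw-\bF$, that is, $\bw=R\mathcal D\bw-R\bF$. Five iterations give $\bw=R^5\mathcal D^5\bw-\sum_{l=0}^4R^{l+1}\mathcal D^l\bF$. Now apply Duhamel's formula to $\mathcal D^5\bw$.
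\end{proof}

\section{The quasilinear equation}

\subsection{Frozen coefficients}
Put $n(\sigma)=\partial_\sigma N(x,\sigma)$. Our system takes the form
\begin{equation}\label{ql}
(Q+n(\sigma)\Pi)\,\partial\bu=b\,\partial_x\bu+\bff .
\end{equation}

\begin{lemma}\label{lin}
Let $B=Q+n\Pi$, where $n\in C^1((-\infty,T];L_\infty)$ is real and $|n|\le c_0/2$.

$1^\circ$. If a real $\bw\in C^1((-\infty,T];H^1)$ vanishes for $\tau\le0$ and satisfies $B\partial\bw=b\partial_x\bw+\bg$, then
\begin{equation}\label{en}
\|\bw(\tau)\|_2\le C\int_0^\tau\bigl(\|\partial n\|_\infty\|\bw\|_2+\|\bg\|_2\bigr)\,d\tau' .
\end{equation}

$2^\circ$. Suppose that $n$ and a real $\bg$ are infinitely differentiable in $\tau$, with values in $L_\infty$ and $L_2$ respectively, and that $\bg=0$ for $\tau\le0$. Then this equation has a solution $\bw\in\mathfrak S_T$.
\end{lemma}

\begin{proof}
Since $(b\partial_x\bw,\bw)=0$, we have $\partial(B\bw,\bw)=((\partial B)\bw,\bw)+2(\bg,\bw)$. This proves $1^\circ$.

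Let $P_m$ be the Fourier projection onto the frequencies $|\xi|\le m$. The equation $P_mB\partial\bw_m=b\partial_x\bw_m+P_m\bg$ is a linear ordinary differential equation in the range of $P_m$. Solve it with $\bw_m(0)=0$, and differentiate it $j$ times in $\tau$. The same identity, Gronwall's lemma, and induction on $j$ bound $\sup_{\tau\le T}\|\partial^j\bw_m\|_2$ independently of $m$. A weak limit $\bw$ solves the equation, and the equation shows that $\partial_x\partial^j\bw\in L_2$, with bounds uniform in $\tau\le T$. Hence $\bw\in\mathfrak S_T$.
\end{proof}

Applied to the difference of two solutions of \eqref{ql}, inequality \eqref{en} and Gronwall's lemma show that \emph{the solution is unique}.

\subsection{The norms}
For an integer $r$ put $s=2r$ and
$$
E(\bu)=\sup_{\tau\le T}\Bigl(\sum_{j\le s}\|\partial^j\bu\|_2+\sum_{j\le s-1}\|\partial_x\partial^j\bu\|_2\Bigr).
$$
Note that $\|\partial^j\bu\|_q\le CE(\bu)$ for $j\le s-1$ and $2\le q\le\infty$. We define a norm $\tn\cdot$ and a number $\Lambda\ge1$ in two cases.

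\emph{Case A}: $p\ge5$. We take $r=6$, any $T>0$, and $\Lambda=\eps^{-2}$, and put
$$
\tn\bu=E(\bu)+\sum_{j\le r}\sup_{\tau\le T}\Bigl(\jp{\eps^2\tau}^{7/24}\|\partial^j\bu\|_8+\jp{\eps^2\tau}^{1/3}\|\partial^j\bu\|_\infty\Bigr).
$$

\emph{Case B}: $p\in\{2,3,4\}$. We fix $0<\delta<1/4$ and an integer $r\ge1+6/\delta$. We take $T=\eps^{-2}\Theta$ with $\Theta\ge1$, and put
\begin{gather*}
\Lambda=\eps^{-2}\Theta^{(4-p)/3+8\delta},\\
\tn\bu=E(\bu)+\sum_{j\le r}\Bigl(\Theta^{1/4-\delta}[\partial^j\bu]_{4,4}+\Theta^{1/3-\delta}[\partial^j\bu]_{3,\infty}\Bigr).
\end{gather*}

In both cases
\begin{equation}\label{int}
\int_0^T\Bigl(\sum_{j\le r}\|\partial^j\bu\|_\infty\Bigr)^{p-1}d\tau\le C\Lambda\tn\bu^{p-1}.
\end{equation}
In Case~A this holds because $(p-1)/3>1$. In Case~B the integral is at most $CT\Theta^{(p-1)(\delta-1/3)}\tn\bu^{p-1}$, because $p-1\le3$.

In Case~B we also have, for $\bu\in\mathfrak S_T$,
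\begin{equation}\label{LK}
[\partial^l\bu]_{4,4}\le C\Theta^{-1/4+2\delta}\tn\bu,\qquad l\le r+6 .
\end{equation}
Indeed, let $l>r$ and $\eta=(l-r)/(s-1-r)$, so that $\eta\le\delta$. Apply the Landau--Kolmogorov inequality in $L_4(-\infty,T)$ for each $x$, and then H\"older's inequality in $x$. This gives $[\partial^l\bu]_{4,4}\le C[\partial^r\bu]_{4,4}^{1-\eta}[\partial^{s-1}\bu]_{4,4}^\eta$, and the last factor is at most $CE(\bu)^\eta$.

\subsection{Estimates of products}
Let $\bu=(\sigma,v)$ and $\widetilde\bu=(\widetilde\sigma,\widetilde v)$ belong to $\mathfrak S_T$. Assume that $\tn\bu$ is so small that $|\sigma|\le\sigma_*$ and $|\partial^j\sigma|\le1$ for $j\le r$. We call
$$
\cP=|\partial^{j_0}\widetilde\sigma|\prod_{i=1}^{p-1}|\partial^{j_i}\sigma|
$$
an \emph{admissible product of order $m$} if $j_0+\dots+j_{p-1}\le m\le s+1$ and all $j_i\le s$. Since $s=2r$, at most one of the $j_i$ exceeds $r$.

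By the Leibniz rule, the chain rule, and \eqref{N}, the functions
\begin{equation}\label{leib}
\partial^l\bigl(n(\sigma)\partial\widetilde\sigma\bigr)\quad(l\le s-1),\qquad
\partial^l\bigl(n(\sigma)\partial\widetilde\sigma\bigr)-n(\sigma)\partial^{l+1}\widetilde\sigma\quad(l\le s)
\end{equation}
are bounded by $C$ times a finite sum of admissible products of order $l+1$. If a term contains more than $p-1$ derivatives of $\sigma$, we keep the $p-1$ highest and bound the others by $1$.

\begin{lemma}\label{prod}
Let $X=\tn\bu^{p-1}\tn{\widetilde\bu}$. Every admissible product satisfies
\begin{equation}\label{p1}
\sup_{\tau\le T}\|\cP\|_2\le CX,\qquad\int_0^T\|\cP\|_2\,d\tau\le C\Lambda X .
\end{equation}
In Case~A,
\begin{equation}\label{p2}
\|\cP\|_2\le CX\jp{\eps^2\tau}^{-4/3},\qquad\|\cP\|_1\le CX\jp{\eps^2\tau}^{-7/6}.
\end{equation}
In Case~B,
\begin{equation}\label{p3}
[\cP]_{3,2}\le CX\Theta^{-1/3+\delta},\qquad[\cP]_{4,2}\le CX\Theta^{-1/4+\delta},
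\end{equation}
and, if $\cP$ has order $r+6$,
\begin{equation}\label{p4}
\int_0^T\|\cP\|_{4/p}\,d\tau\le CX\eps^{-2}\Theta^{1-p/4+8\delta}.
\end{equation}
\end{lemma}

\begin{proof}
Estimate the factor with the highest derivative in $L_2$, and the other $p-1$ factors in $L_\infty$. Then \eqref{p1} follows from \eqref{int} and H\"older's inequality in time, and the first bound in \eqref{p2} follows from $p-1\ge4$. For the second bound in \eqref{p2}, estimate four of the lower factors in $L_8$ instead; note that $4\cdot\frac7{24}=\frac76$.

For the first bound in \eqref{p3}, estimate one lower factor in $[\,\cdot\,]_{3,\infty}$, and the other lower factors uniformly. The second bound follows from the first and from $[\cP]_{4,2}\le[\cP]_{3,2}^{3/4}\sup\|\cP\|_2^{1/4}$.

Finally, by H\"older's inequality the integral in \eqref{p4} is at most $T$ times the product of the norms $[\,\cdot\,]_{4,4}$ of the $p\le4$ factors. Apply \eqref{LK} to each factor.
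\end{proof}

\subsection{The main estimate}

\begin{proposition}\label{main}
Assume Condition~\emph{\ref{dec}}. Let $\bu,\widetilde\bu\in\mathfrak S_T$, with $\tn\bu$ small as above, and let
$$
(Q+n(\sigma)\Pi)\,\partial\widetilde\bu=b\,\partial_x\widetilde\bu+\bff .
$$
Suppose that $\bff$ vanishes outside $[0,2]$ and satisfies the inequality in \eqref{src}. Then
\begin{equation}\label{maineq}
\tn{\widetilde\bu}\le C_*a+C_*\Lambda\tn\bu^{p-1}\tn{\widetilde\bu}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Energy.} Apply \eqref{en} to $\partial^j\widetilde\bu$, $j\le s$. The right-hand side $\bg$ consists of $\partial^j\bff$ and of the second function in \eqref{leib}, with $l=j$. The latter is covered by \eqref{p1}. The term $\|\partial n(\sigma)\|_\infty\|\partial^j\widetilde\bu\|_2$ is covered by \eqref{int}. Hence $\|\partial^j\widetilde\bu\|_2\le C(a+\Lambda X)$. For $j\le s-1$, the equation and \eqref{p1} give the same bound for $\partial_x\partial^j\widetilde\bu$. Thus
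$$
E(\widetilde\bu)\le C(a+\Lambda X).
$$

\emph{Decay.} We have $\partial\widetilde\bu+i\cL\widetilde\bu=\bF_0+\bF_1$, where
$$
\bF_0=Q^{-1}\bff,\qquad\bF_1=-Q^{-1}n(\sigma)\Pi\,\partial\widetilde\bu .
$$
Apply \eqref{repreq} to $\partial^j\widetilde\bu$, $j\le r$. Only the derivatives $\partial^l\bF_0$ and $\partial^l\bF_1$ with $l\le r+5\le s-1$ occur. The latter are bounded by admissible products of order $r+6$. By \eqref{R}, the $L_q$-norm of the finite sum in \eqref{repreq}, for $q\ge2$, is bounded by the $L_2$-norms of these derivatives.

Consider Case~A, with $q=8$ or $q=\infty$. By \eqref{deceq} and \eqref{p2}, the contribution of $\bF_1$ to the integral in \eqref{repreq} has $L_q$-norm at most
$$
CX\int_0^\tau\jp{\eps^2(\tau-\tau')}^{-\theta(q)}\jp{\eps^2\tau'}^{-7/6}d\tau'\le CX\eps^{-2}\jp{\eps^2\tau}^{-\theta(q)}.
$$
Its contribution to the finite sum is at most $CX\jp{\eps^2\tau}^{-4/3}$. The whole contribution of $\bF_0$ is at most $Ca\jp{\eps^2\tau}^{-\theta(q)}$. Since $\theta(8)=7/24$ and $\theta(\infty)=1/3$, we obtain \eqref{maineq}.

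Consider Case~B. Estimate the integral in \eqref{repreq} by Minkowski's inequality and Proposition~\ref{avg}. For $\bF_0$ take $\beta=1$; this contributes at most $Ca$ to $\tn{\widetilde\bu}$. For $\bF_1$ take $\beta=4/p$ and use \eqref{p4}. After multiplication by the weights in $\tn\cdot$, the two norms are bounded by $CX\eps^{-2}$ times $\Theta$ to the powers
\begin{gather*}
\bigl(\tfrac14-\delta\bigr)+\bigl(\tfrac1{12}-\tfrac p{12}+\delta\bigr)+\bigl(1-\tfrac p4+8\delta\bigr),\\
\bigl(\tfrac13-\delta\bigr)+\bigl(-\tfrac p{12}+\delta\bigr)+\bigl(1-\tfrac p4+8\delta\bigr).
\end{gather*}
Both equal $(4-p)/3+8\delta$, so the contribution is at most $C\Lambda X$. In the finite sum, $\bF_1$ contributes at most $CX$, by \eqref{p3}. Finally, $\bF_0$ is supported in $[0,2]$, so its norm $[\,\cdot\,]_{\alpha,2}$, and those of its derivatives, are at most $CaT^{-1/\alpha}\le Ca\Theta^{-1/\alpha}$. This contributes at most $Ca$.
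\end{proof}

\subsection{Existence of solutions}

\begin{theorem}\label{abs}
Assume Condition~\emph{\ref{dec}} and \eqref{src}. In each of Cases~A and~B there is $c>0$ with the following property. If $\Lambda a^{p-1}\le c$, then \eqref{ql} has a unique solution on $(-\infty,T]$, and $\tn\bu\le Ca$.
\end{theorem}

\begin{proof}
Let $\bff_m$ be the convolution of $\bff$ in time with a mollifier supported in $[0,2^{-m}]$. It satisfies the assumptions of Proposition~\ref{main}, and $\int\|\bff_m-\bff\|_2\,d\tau\le C2^{-m}a$. Put $\bu_0=0$. By Lemma~\ref{lin}, define $\bu_{m+1}\in\mathfrak S_T$ as the solution of
$$
(Q+n(\sigma_m)\Pi)\,\partial\bu_{m+1}=b\,\partial_x\bu_{m+1}+\bff_{m+1}.
$$
The norms $\tn{\bu_m}$ are finite, because $T$ is finite. If $c$ is small, \eqref{maineq} gives by induction $\tn{\bu_m}\le2C_*a$. As $\Lambda\ge1$, the number $a$ is small, so the iteration is well defined.

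For $m\ge1$ the difference $\bu_{m+1}-\bu_m$ solves the same equation as $\bu_{m+1}$, with the source
$$
\bigl(n(\sigma_{m-1})-n(\sigma_m)\bigr)\Pi\,\partial\bu_m+\bff_{m+1}-\bff_m .
$$
Let $d_m=\sup_{\tau\le T}\|\bu_{m+1}-\bu_m\|_2$. From \eqref{en}, \eqref{N}, and \eqref{int} we obtain
$$
d_m\le C\Lambda a^{p-1}(d_m+d_{m-1})+C2^{-m}a .
$$
For small $c$ it follows that $\sum d_m<\infty$. So $\bu_m$ converges in $L_2$, uniformly in $\tau$, to a function $\bu$. The bound on $E(\bu_m)$ and interpolation give convergence of $\partial\bu_m$ in $L_2$ and of $\bu_m$ in $L_\infty$. Hence $\bu$ satisfies \eqref{ql}. By weak compactness $\tn\bu\le2C_*a$. In particular, $\bu\in C^1((-\infty,T];H^1)$.
\end{proof}

\section*{Chapter 2. The periodic operator in $L_2(\R;\mathbb C^2)$}

In this chapter $\kappa$ and $\rho$ have period $1$ and satisfy Condition~\ref{imp}, and $\cL=iQ^{-1}b\,\partial_x$.

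\section{The band functions}

\subsection{The monodromy matrix}
The constant unitary substitution $\bu=(y_1,-iy_2)$ turns the equation $\cL\bu=z\bu$ into
\begin{equation}\label{can}
y_1'=-z\rho\,y_2,\qquad y_2'=z\kappa\,y_1 .
\end{equation}
We use these coordinates in the whole chapter. Let $\Phi(x,z)$ be the fundamental matrix of \eqref{can}, with $\Phi(0,z)=I$. It is entire in $z$ and real for real $z$, and $\det\Phi=1$. Put
$$
M(z)=\Phi(1,z),\qquad\Delta(z)=\tfrac12\tr M(z),\qquad\ell=\int_0^1\sqrt{\rho\kappa}\,dx .
$$

\begin{lemma}\label{Phi}
For $0\le x\le1$ and $z\in\mathbb C$ we have $|\Phi(x,z)|\le Ce^{\ell|\im z|}$. Consequently, $\Phi$, $\Phi^{-1}$, $\partial_z\Phi$, $\Delta'$, and $\Delta''$ are bounded for real $z$.
\end{lemma}

\begin{proof}
Let $Z$ be smooth first, and put $\mathcal W=Z^{-1}|y_1|^2+Z|y_2|^2$. Since $\rho/Z=\kappa Z=\sqrt{\rho\kappa}$, the system \eqref{can} gives
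$$
|\mathcal W'|\le\bigl(2|\im z|\sqrt{\rho\kappa}+|(\log Z)'|\bigr)\mathcal W .
$$
This proves the estimate, with a constant depending only on the bounds of $Z$ and the variation of $\log Z$. In general, keep $\sqrt{\rho\kappa}$ fixed and approximate $Z$ in $L_1(0,1)$ by smooth functions for which these quantities stay bounded. The fundamental matrices converge. The last assertion follows from $\det\Phi=1$ and Cauchy's inequalities.
\end{proof}

\subsection{The quasimomentum}
Let $\cL(k)$, $k\in\R$, be the operator on $(0,1)$ with the boundary condition $y(1)=e^{ik}y(0)$. It is selfadjoint and has compact resolvent. Its eigenvalues are the roots of $\Delta(z)=\cos k$. Hence, for $\im z>0$, the matrix $M(z)$ has no eigenvalue on the unit circle. Its eigenvalue inside the circle can be written as $e^{ik(z)}$, where $k(z)$ is analytic in the upper half-plane and
$$
\cos k(z)=\Delta(z).
$$

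The function $\gamma=\im k$ is the logarithm of the spectral radius of $M$. It is positive and harmonic for $\im z>0$, and continuous up to the real axis. On that axis it vanishes exactly where $|\Delta|\le1$. By the Poisson representation,
\begin{equation}\label{poi}
\gamma(z)=\ell_0\im z+\frac{\im z}\pi\int_\R\frac{\gamma(\zeta)\,d\zeta}{|\zeta-z|^2},\qquad
\ell_0=\lim_{y\to+\infty}\frac{\gamma(iy)}y .
\end{equation}
We have
\begin{equation}\label{l0}
c_0\le\ell_0\le\ell .
\end{equation}
The upper bound follows from Lemma~\ref{Phi}. For the lower one, let $z=iy$ and $y_2=i\widetilde y_2$. Then \eqref{can} becomes $y_1'=y\rho\widetilde y_2$, $\widetilde y_2'=y\kappa y_1$. All terms of the iteration series for this system are nonnegative. Comparing them with the case $\rho=\kappa=c_0$, we get $\cosh\gamma(iy)=\Delta(iy)\ge\cosh(c_0y)$.

We call the components $I$ of the set $\{z\in\R:|\Delta(z)|<1\}$ \emph{bands}. The function $k(z)$ extends analytically across each band and is real there. By \eqref{poi} and the Cauchy--Riemann equations,
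\begin{equation}\label{k1}
k'(z)=\ell_0+\frac1\pi\int_\R\frac{\gamma(\zeta)\,d\zeta}{(\zeta-z)^2},\qquad z\in I .
\end{equation}
In particular, $k'\ge c_0$. So $k$ maps $I$ increasingly onto an interval $\cK=(\pi l,\pi(l+1))$, $l\in\mathbb Z$, and $|I|\le\pi/c_0$. Also $|I|\ge c$, because $\Delta$ changes by $2$ on $I$ and $\Delta'$ is bounded. We put $\jp I=1+\operatorname{dist}(0,I)$. These bounds on $|I|$ imply
\begin{equation}\label{sum}
\sum_I\jp I^{-2}<\infty .
\end{equation}

\begin{lemma}\label{k3}
On every band, $k'''(z)\ge c\jp I^{-4}$.
\end{lemma}

\begin{proof}
By \eqref{k1}, $k'''(z)=\frac6\pi\int\gamma(\zeta)(\zeta-z)^{-4}d\zeta$. So it suffices to show that $\gamma$ is not identically zero on $\R$. The iteration series for \eqref{can} gives $\Delta(z)=1-\frac12\overline\rho\,\overline\kappa z^2+O(z^3)$. Hence all small real $z\ne0$ lie in bands, and
$$
k'(z)^2=\frac{\Delta'(z)^2}{1-\Delta(z)^2}\to\overline\rho\,\overline\kappa,\qquad z\to0 .
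$$
If $\gamma=0$ on $\R$, then \eqref{k1} and \eqref{l0} give $\sqrt{\overline\rho\,\overline\kappa}=\ell_0\le\int_0^1\sqrt{\rho\kappa}\,dx$. This is the case of equality in the Cauchy--Schwarz inequality. Then $\rho/\kappa$ is constant, contrary to Condition~\ref{imp}.
\end{proof}

\subsection{The group velocity}
Fix a band $I$, and let $\omega:\cK\to I$ be the inverse of $k(z)$. Put $w=\omega'=1/k'$ and $w_*=\sup_\cK w$. Then $0<w\le w_*\le1/c_0$.

\begin{proposition}\label{vel}
The interval $\cK$ splits into at most two intervals on which $w$ is strictly monotone. Moreover,
\begin{equation}\label{veleq}
w'(k)^2\ge c\jp I^{-4}\bigl(w_*-w(k)\bigr),\qquad k\in\cK .
\end{equation}
\end{proposition}

\begin{proof}
Let $m=c\jp I^{-4}$ be the bound from Lemma~\ref{k3}. The function $k'$ is strictly convex on $I$, which proves the first assertion. It approaches its infimum $1/w_*$ at a point $z_*$ of the closure of $I$. For $z\in I$ we have $|k''(z)|\ge m|z-z_*|$, and by convexity
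$$
k'(z)-1/w_*\le|k''(z)|\,|z-z_*|\le k''(z)^2/m .
$$
Now $w'=-k''w^3$ and $w_*-w=(k'-1/w_*)ww_*$. Therefore
$$
(w')^2\ge m(w_*-w)\,w^5/w_* .
$$
This proves \eqref{veleq} wherever $w\ge c_2$, for any fixed $c_2>0$.

Differentiating the identity $\Delta(\omega(k))=\cos k$, we get
$$
\Delta'w=-\sin k,\qquad\Delta''w^2+\Delta'w'=-\cos k .
$$
By Lemma~\ref{Phi} we can choose $c_2$, independently of $I$, so that $w<c_2$ implies $|\sin k|\le1/2$ and $|\Delta''|w^2\le1/4$. Then $|\Delta'w'|\ge1/2$, and so $|w'|\ge c$. Since $w_*\le1/c_0$, inequality \eqref{veleq} holds in this case too.
\end{proof}

\subsection{The Bloch projections}
For $k\in\cK$ let $\psi(x,k)=\Phi(x,\omega(k))\xi(k)$, $\xi(k)\in\mathbb C^2$, be the eigenfunction of $\cL(k)$ with the eigenvalue $\omega(k)$. We normalize it by $\int_0^1\psi^*Q\psi\,dx=1$. This eigenvalue is simple, since $e^{ik}\ne e^{-ik}$.

\begin{proposition}\label{var}
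Let $x,x'\in[0,1]$. As a function of $k\in\cK$, the matrix $\psi(x,k)\psi(x',k)^*$ is bounded by $C$, and its total variation is at most $C\jp I$.
\end{proposition}

\begin{proof}
By Lemma~\ref{Phi} and the bound on $|I|$, it suffices to prove this for $\xi\xi^*$. The normalization and the bound on $\Phi^{-1}$ give $|\xi|\le C$.

On a band $M_{12}\ne0$, since $M$ has no real eigenvalues there. So $\xi$ is proportional to $(M_{12},e^{ik}-M_{11})$. Using $|e^{ik}-M_{11}|^2=-M_{12}M_{21}$, we find
$$
\xi\xi^*=\frac1{d(z)}\left(A(z)+i\sin k\begin{pmatrix}0&-1\\1&0\end{pmatrix}\right),\qquad z=\omega(k),
$$
where
$$
A=\begin{pmatrix}M_{12}&\frac12(M_{22}-M_{11})\\ \frac12(M_{22}-M_{11})&-M_{21}\end{pmatrix},\qquad
d=\tr\Bigl(A\int_0^1\Phi^TQ\Phi\,dx\Bigr).
$$
The function $d$ does not vanish on the bands.

Each of the finitely many functions $A_{ij}/d$ and $(1-\Delta^2)/d^2$ is a quotient $U/V$ of entire functions of exponential type, and does not depend on $I$. Either the quotient is constant, or $U'V-UV'$ is a nonzero entire function of exponential type. In the latter case Jensen's formula shows that $U'V-UV'$ has $O(\varrho)$ zeros in the disc $|z|\le\varrho$, $\varrho\ge1$. Thus each quotient has at most $C\jp I$ intervals of monotonicity on $I$. The same holds for $\sin k/d$, which has constant sign on $I$ and whose square is $(1-\Delta^2)/d^2$. All these functions are bounded, because $|\xi|\le C$. The claim follows.
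\end{proof}

\section{Decay of the operator $e^{-it\cL}$}

\subsection{An oscillatory integral}
We use the van der Corput lemma \cite[Chapter~VIII, \S1.2]{St}. For a real smooth $\phi$ on an interval, it states that $|\int e^{i\phi}|\le C\lambda^{-1}$ if $\phi'$ is monotone and $|\phi'|\ge\lambda$, and that $|\int e^{i\phi}|\le C\lambda^{-1/2}$ if $|\phi''|\ge\lambda$. The constant $C$ is absolute.

For $t\ge1$ and $d\ge0$ put $c_3=1+2/c_0$ and
$$
\Psi_t(d)=\begin{cases}t^{-1/3},&d\le t^{1/3},\\(td)^{-1/4},&t^{1/3}<d\le c_3t,\\d^{-1},&d>c_3t.\end{cases}
$$
Summing over each of the three ranges, we obtain, uniformly in $x_0\in\R$,
\begin{equation}\label{lq}
\bigl\|\Psi_t(|j-x_0|)\bigr\|_{\ell_q(j\in\mathbb Z)}\le Ct^{-\theta(q)},\qquad4<q\le\infty .
\end{equation}

\begin{lemma}\label{osc}
For $t\ge1$, $j\in\mathbb Z$, and any interval $\cK'\subset\cK$,
$$
\Bigl|\int_{\cK'}e^{i(jk-t\omega(k))}dk\Bigr|\le C\jp I^2\,\Psi_t(|j-w_*t|).
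$$
\end{lemma}

\begin{proof}
We may assume that $u=w_*-w$ is monotone on $\cK'$. Let $m=c\jp I^{-4}\le1$ be the constant in \eqref{veleq}, and let $d=|j-w_*t|$. The phase $\phi=jk-t\omega$ satisfies
$$
\phi'=(j-w_*t)+tu,\qquad|\phi''|=t|u'|\ge t\sqrt{mu}.
$$
For $\eta>0$, the sets $\{u\le\eta\}$ and $\{u>\eta\}$ are intervals. The first has length at most $2\sqrt{\eta/m}$, since $|(\sqrt u)'|\ge\sqrt m/2$. The integral over the second is at most $Ct^{-1/2}(m\eta)^{-1/4}$.

The choice $\eta=t^{-2/3}$ gives the bound $Cm^{-1/2}t^{-1/3}$.

If $d>t^{1/3}$, take $\eta=d/(2t)$. On $\{u\le\eta\}$ we have $|\phi'|\ge d/2$. So the whole integral is at most $Cd^{-1}+Cm^{-1/4}(td)^{-1/4}$, and $d^{-1}\le(td)^{-1/4}$.

If $d>c_3t$, the set $\{u>\eta\}$ is empty, and only the term $Cd^{-1}$ remains.
\end{proof}

\subsection{Summation over the bands}

\begin{theorem}\label{micro}
Let $h$ satisfy \eqref{h}. For $4<q\le\infty$, $0<\eps\le1$, and $|t|\ge1$,
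$$
\|e^{-it\cL}h(\cL/\eps)\|_{L_1\to L_q}\le C|t|^{-\theta(q)}.
$$
\end{theorem}

\begin{proof}
The operator $\cL$ is the direct integral of the operators $\cL(k)$, with $k$ taken modulo $2\pi$. For $k\notin\pi\mathbb Z$, the operator $\cL(k)$ has exactly one eigenvalue in each band and no others. The intervals $\cK$ and $-\cK$ together cover the circle once, up to two points. The eigenfunction for $-k$ is the complex conjugate of $\psi(\cdot,k)$.

Therefore $e^{-it\cL}h(\cL/\eps)$ is the sum, over all bands $I$, of the integral operators with the kernels $K_I(x,x')Q(x')$. For $x,x'\in[0,1)$ and $j,j'\in\mathbb Z$,
$$
K_I(x+j,x'+j')=\frac1{2\pi}\sum_\pm\int_\cK e^{i(\pm(j-j')k-t\omega(k))}\,h(\omega(k)/\eps)\,G_\pm(k)\,dk .
$$
Here $G_+=\psi(x,k)\psi(x',k)^*$, and $G_-$ is its entrywise complex conjugate.

By \eqref{h} and $\eps\le1$, the supremum and the variation of $h(z/\eps)$ on $I$ are at most $C\jp I^{-5}$. By Proposition~\ref{var}, the supremum and the variation of the whole amplitude are at most $C\jp I^{-4}$. Integrate by parts, using Lemma~\ref{osc} for the primitive of the exponential; for $t\le-1$ use its complex conjugate. We get
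$$
|K_I(x+j,x'+j')|\le C\jp I^{-2}\sum_\pm\Psi_{|t|}\bigl(|j-j'\pm w_*t|\bigr).
$$
By \eqref{lq}, the $L_q$-norm of $K_I$ in the first variable is at most $C\jp I^{-2}|t|^{-\theta(q)}$, uniformly in the second variable. This bounds the $(L_1\to L_q)$-norm of the corresponding operator. It remains to use \eqref{sum}.
\end{proof}

\section*{Chapter 3. Equations with rapidly oscillating coefficients}

\section{Main results}

\subsection{The scaling transformation}
Let $\cL_\eps=iQ(x/\eps)^{-1}b\,\partial_x$, and let $\cL$ be the operator of Chapter~2.

\begin{theorem}\label{disp}
Assume Condition~\emph{\ref{imp}}, and let $h$ satisfy \eqref{h}. For $4<q\le\infty$, $0<\eps\le1$, and $\tau\in\R$,
$$
\|e^{-i\tau\cL_\eps}h(\cL_\eps)\|_{L_1\to L_q}\le C\jp{\eps^2\tau}^{-\theta(q)}.
$$
\end{theorem}

\begin{proof}
Put $R=(I-i\cL_\eps)^{-1}$. The operator in question is $R\,\varphi(\cL_\eps)R$, where $\varphi(z)=e^{-i\tau z}h(z)(1-iz)^2$ is bounded by $1$. By \eqref{R}, its norm is at most $C$. This settles the case $\eps^2|\tau|\le1$.

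Let $\eps^2|\tau|>1$ and $(S_\eps\bg)(y)=\bg(\eps y)$. Then $\cL_\eps=\eps^{-1}S_\eps^{-1}\cL S_\eps$ and $\|S_\eps\bg\|_q=\eps^{-1/q}\|\bg\|_q$. Apply Theorem~\ref{micro} with $t=\tau/\eps$. Since $1-1/q=3\theta(q)$, the norm is at most
$$
C\eps^{1/q-1}|\tau/\eps|^{-\theta(q)}=C|\eps^2\tau|^{-\theta(q)}.\qedhere
$$
\end{proof}

Thus Condition~\ref{dec} holds for $\cL_\eps$, with constants independent of $\eps$. The bounds \eqref{ell} and \eqref{N} are also unaffected by the scaling. So Chapter~1 applies to \eqref{sys}.

\subsection{Absence of shocks}

\begin{theorem}\label{global}
Assume \eqref{ell}, \eqref{N} with $p\ge5$, and Condition~\emph{\ref{imp}}. There are $c,C>0$ with the following property. Let $0<\eps\le1$, let $\bff$ satisfy \eqref{src} with $s=12$, and let
$$
a^{p-1}\le c\eps^2 .
$$
Then \eqref{sys} has a unique solution $\bu$ on the whole time axis. For $\tau\ge0$,
\begin{gather}
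\sum_{j\le12}\|\partial^j\bu\|_2+\sum_{j\le11}\|\partial_x\partial^j\bu\|_2\le Ca,\label{g1}\\
\sum_{j\le6}\|\partial^j\bu\|_\infty\le Ca\jp{\eps^2\tau}^{-1/3}.\label{g2}
\end{gather}
For $\tau\ge1$, the bound \eqref{g2} holds also for $\|\partial_x\bu\|_\infty$. Moreover, there is $\bu_+\in L_2$ such that
\begin{equation}\label{g3}
\|\bu(\tau)-e^{-i\tau\cL_\eps}\bu_+\|_2\le Ca^p\eps^{-2}\jp{\eps^2\tau}^{-1/3},\qquad\tau\ge1 .
\end{equation}
\end{theorem}

\begin{proof}
Apply Theorem~\ref{abs} in Case~A. Here $\Lambda=\eps^{-2}$ does not depend on $T$. By uniqueness, the solutions for different $T$ agree. This gives a global solution with \eqref{g1} and \eqref{g2}. For $\tau\ge1$ the equation gives $|\partial_x\bu|\le C|\partial\bu|$ and
$$
\|\partial(e^{i\tau\cL_\eps}\bu)\|_2\le C\|\sigma\|_\infty^{p-1}\|\partial\sigma\|_2\le Ca^p\jp{\eps^2\tau}^{-4/3}.
$$
Integration from $\tau$ to $\infty$ yields \eqref{g3}.
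\end{proof}

\subsection{Delay of shocks}

\begin{theorem}\label{long}
Assume \eqref{ell}, \eqref{N} with $p\in\{2,3,4\}$, and Condition~\emph{\ref{imp}}. Let $\nu>0$ satisfy $(4-p)\nu<3$. There are an integer $s$ and $c,C>0$ with the following property. Let $0<\eps\le1$, let $\bff$ satisfy \eqref{src}, and let $\mu=a^{p-1}\eps^{-2}\le c$. Then \eqref{sys} has a unique solution for
$$
\tau\le T=\eps^{-2}(c/\mu)^\nu,
$$
and $E(\bu)\le Ca$.
\end{theorem}

\begin{proof}
Choose $\delta\in(0,1/4)$ so that $\nu\bigl((4-p)/3+8\delta\bigr)\le1$. Apply Theorem~\ref{abs} in Case~B, with $\Theta=(c/\mu)^\nu\ge1$. We have $\Lambda a^{p-1}=\mu\Theta^{(4-p)/3+8\delta}\le c$.
\end{proof}

\subsection{The Cauchy problem}\label{cauchy}
Let $\bff=0$ in \eqref{sys}, and prescribe $\bu(0)=\boldsymbol\phi$. We say that $\boldsymbol\phi$ is \emph{compatible of size $a$} if there are real functions $\boldsymbol\phi_0=\boldsymbol\phi,\boldsymbol\phi_1,\dots,\boldsymbol\phi_{s+1}$ with two properties. First, the sum of their norms in $H^1\cap W^1_1$ is at most $a$. Second, the residual of the polynomial $\mathbf P=\sum_j\boldsymbol\phi_j\tau^j/j!$ in \eqref{sys} vanishes at $\tau=0$ together with its first $s$ time derivatives.

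\begin{corollary}\label{cp}
Theorems~\emph{\ref{global}} and~\emph{\ref{long}} hold, with other constants, for the Cauchy problem with compatible data of size $a$.
\end{corollary}

\begin{proof}
Let $\chi(\tau)$ be smooth, equal to $0$ for $\tau\le-1$ and to $1$ near $0$. Let $\bff$ be the residual of $\chi\mathbf P$ for $\tau\le0$, and let $\bff=0$ for $\tau>0$. After a shift of time, $\bff$ satisfies \eqref{src} with $Ca$ in place of $a$. By uniqueness, the corresponding solution equals $\chi\mathbf P$ for $\tau\le0$. So it solves the Cauchy problem for $\tau\ge0$.
\end{proof}

Let $\eps=1$. If the medium is smooth in $y$, the $\boldsymbol\phi_j$ are found recursively from the equation. Then \emph{all} small data in $H^{s+2}\cap W_1^{s+2}$ are compatible, of size comparable with their norm. In a layered medium, small smooth data with compact support away from the interfaces are compatible.

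\section{The sharpness of the results}

\subsection{Breaking of the homogenized waves}\label{simple}
Suppose that the degree of $\overline e$ is exactly $p$, that is, $\partial_\sigma^p\overline e(0)\ne0$. The wave speed in \eqref{hom} is
$$
c(\sigma)=\bigl(\overline\rho\,\overline e'(\sigma)\bigr)^{-1/2}=c(0)+\eta\sigma^{p-1}+O(\sigma^p),\qquad\eta\ne0 .
$$
Fix a real nonzero $\varphi\in C_0^\infty(\R)$. For $\bff=0$, the system \eqref{hom} has the simple wave solution
$$
\sigma\bigl(\xi+\tau c(a\varphi(\xi)),\tau\bigr)=a\varphi(\xi),\qquad v=-\int_0^\sigma\overline e'(\sigma')c(\sigma')\,d\sigma' .
$$
Its first derivatives become unbounded at the time
$$
T_a=(\lambda_*+o(1))\,a^{1-p},\quad a\to0;\qquad\lambda_*^{-1}=\max_\xi\bigl(-\eta(\varphi^{p-1})'(\xi)\bigr)>0 .
$$

Multiply this wave by a smooth function of $\tau$ equal to $0$ for $\tau\le0$ and to $1$ for $\tau\ge1$. The product $\bu^0$ solves \eqref{hom} with a smooth source $\bff_a$. This source does not depend on $\eps$, and it satisfies \eqref{src} with $Ca$ in place of $a$. Thus, for $p\ge5$ and small $\mu$, \emph{the same source $\bff_a$ makes the homogenized solution break at the time $T_a$ and produces a globally regular solution of \eqref{sys}}.

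\subsection{The condition on the impedance}

\begin{proposition}\label{const}
Let $\rho=Z^2\kappa$ with a constant $Z$, and let $e(y,\sigma)=\kappa(y)(\sigma+\sigma^p)$. For all $\eps\in(0,1]$ and small $a$, there is a source of amplitude at most $Ca$ for which the solution of \eqref{sys} cannot be continued beyond the time $Ca^{1-p}$.
\end{proposition}

\begin{proof}
In the variable $X=\int_0^x\kappa(x'/\eps)\,dx'$ the system has constant coefficients. Take the solution of Subsection~\ref{simple} for that system. The corresponding source in \eqref{sys} is $\kappa(x/\eps)\bff_a(X,\tau)$. The claim follows from uniqueness.
\end{proof}

\subsection{The condition on the amplitude}
The next result shows that the restriction $a^{p-1}\le c\eps^2$ in \eqref{g1}, \eqref{g2} cannot be replaced by one that allows $\mu\to\infty$.

\begin{theorem}\label{sharp}
Assume \eqref{ell}, \eqref{N}, and $\partial_\sigma^p\overline e(0)\ne0$. For every $K\ge1$ there is $\mu_0$ with the following property. If $a\le1/\mu_0$ and $a^{p-1}\ge\mu_0\eps^2$, then \eqref{sys} with the source $\bff_a$ has no solution on $(-\infty,T_a)$ such that
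\begin{equation}\label{K}
\|\bu\|_{H^1}+\|\partial\bu\|_\infty\le Ka,\qquad\tau<T_a .
\end{equation}
\end{theorem}

\begin{proof}
Otherwise there are solutions with \eqref{K} along a sequence for which $a\to0$ and $\mu\to\infty$. Then also $\eps\to0$. Fix $\lambda<\lambda_*$ and let $\tau\le\tau_\lambda=\lambda a^{1-p}$. In this proof the constants may depend on $K$ and $\lambda$. On this time interval each derivative of $\bu^0$ is $O(a)$, and the support of $\bu^0(\cdot,\tau)$ has bounded length.

\emph{The approximate solution.} Put $\mathcal E(y,\bu)=(e(y,\sigma),\rho(y)v)$. For a periodic function $G(y)$, let $\widehat G$ be the primitive of $G-\overline G$ with zero mean. Define
\begin{gather*}
\bW=\bu^0+\eps\bW_1+\eps^2\bW_2,\\
\bW_1=b\,\partial\widehat{\mathcal E}(y,\bu^0)+C_0\partial\bu^0,\qquad\bW_2=Y_2(y)\partial^2\bu^0,\qquad y=x/\eps .
\end{gather*}
Then $\bW_1=Y_1(y)\partial\bu^0+O(a^p)$, together with the derivatives in $x$ and $\tau$ at fixed $y$, where $Y_1=b\widehat Q+C_0$. We choose the constant matrix $C_0$ and a periodic Lipschitz matrix $Y_2$ so that
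\begin{equation}\label{cell}
bY_2'=QY_1-bY_1b\overline Q .
\end{equation}
This is possible if the right-hand side has zero mean. Let $m=\overline{\kappa\widehat\rho}$. Integration by parts gives $\overline{\rho\widehat\kappa}=-m$. So the mean equals
$$
\begin{pmatrix}0&m\\-m&0\end{pmatrix}+\overline QC_0-bC_0b\overline Q,
$$
and it vanishes for $C_0=\begin{pmatrix}0&-m/\overline\kappa\\0&0\end{pmatrix}$.

Consider the residual $\mathbf r=\partial\mathcal E(x/\eps,\bW)-b\partial_x\bW-\bff_a$. Its terms of order $\eps^0$ cancel, by \eqref{hom} and the choice of $\bW_1$. Up to $O(a^p)$, the coefficient of $\eps$ is
$$
QY_1\partial^2\bu^0-bY_1\partial_x\partial\bu^0-bY_2'\partial^2\bu^0 .
$$
Here $\partial_x\bu^0=b\overline Q\partial\bu^0-b\bff_a+O(a^p)$. By \eqref{cell},
$$
\|\mathbf r(\tau)\|_2\le C\bigl(\eps^2a+\eps a^p+\eps a\,\mathbf 1_{[0,1]}(\tau)\bigr).
$$

\emph{Comparison.} Let $\sigma_W$ be the first component of $\bW$. The difference $\bu-\bW$ solves the equation of Lemma~\ref{lin} with $n=n(\sigma)$ and
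$$
\bg=\bigl(n(\sigma_W)-n(\sigma)\bigr)\Pi\,\partial\bW-\mathbf r .
$$
By \eqref{K}, we have $\|\partial n\|_\infty\le Ca^{p-1}$ and $\|\bg\|_2\le Ca^{p-1}\|\bu-\bW\|_2+\|\mathbf r\|_2$. Since $a^{p-1}\tau_\lambda=\lambda$, inequality \eqref{en} and Gronwall's lemma give
$$
\|\bu(\tau_\lambda)-\bu^0(\tau_\lambda)\|_2\le Ca(\eps+\mu^{-1})=o(a).
$$

\emph{The contradiction.} It follows that $a^{-1}\sigma(\cdot+c(0)\tau_\lambda,\tau_\lambda)$ converges in $L_2$ to the function $\psi_\lambda$ defined by $\psi_\lambda(\xi+\lambda\eta\varphi(\xi)^{p-1})=\varphi(\xi)$. By \eqref{K} and weak compactness,
$$
K^2\ge\|\psi_\lambda'\|_2^2=\int_\R\frac{\varphi'(\xi)^2\,d\xi}{1+\lambda\eta(\varphi^{p-1})'(\xi)}
$$
for all $\lambda<\lambda_*$. At $\lambda=\lambda_*$ the denominator is smooth and nonnegative, and it vanishes at a point where $\varphi'\ne0$. So the integral diverges at $\lambda=\lambda_*$. This contradicts Fatou's lemma.
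\end{proof}

\section{Application of the general results: layered rods and gas dynamics}

\subsection{Layered rods}
Suppose that a period consists of finitely many homogeneous layers, not all of the same impedance. Then Condition~\ref{imp} holds, however small the contrast is; the constants depend on the contrast.

If the strain in each layer is $\kappa\sigma+O(\sigma^5)$, then Theorem~\ref{global} applies, and small localized waves never break. Yet they do break in each of the materials taken alone, provided its nonlinearity has finite degree (Subsection~\ref{simple}).

In the medium of LeVeque and Yong \cite{LeY}, $e(y,\sigma)=\kappa(y)\log(1+\sigma)$, so $p=2$. For $a\le c\eps^2$ and any $\nu<3/2$, Theorem~\ref{long} gives the life span $\eps^{-2}(c\eps^2/a)^\nu$. The homogenized wave breaks at a time of order $a^{-1}$.

\subsection{Gas dynamics}
In Lagrangian coordinates, a regular flow of a polytropic gas with the entropy $S(x)$ satisfies
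$$
\partial_\tau V=\partial_xv,\qquad\partial_\tau v+\partial_xP=0,\qquad V=(e^{S(x)}/P)^{1/\gamma},
$$
where $\gamma>1$ is the adiabatic exponent. Near the rest state $P=P_0$, $v=0$, put $\sigma=P_0-P$. We obtain \eqref{sys} with $\eps=1$, $p=2$, $\rho=1$, and $\kappa$ proportional to $e^{S/\gamma}$. Corollary~\ref{cp} gives the following statement.

\begin{corollary}
Let the entropy $S$ be smooth, periodic, and nonconstant. Take the initial data $(P_0-P,v)=a\boldsymbol\phi$, where $\boldsymbol\phi\in C_0^\infty(\R;\R^2)$. For every $\nu<3/2$ and all sufficiently small $a>0$, the flow has no shock for $0\le\tau\le a^{-\nu}$.
\end{corollary}

For constant entropy the breaking time is of order $a^{-1}$ \cite{Lax}.

\end{document}
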